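\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\bb}{\mathbf b}
\newcommand{\vep}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Comparison for Isaacs equations]{Comparison results for uniformly
elliptic Isaacs equations with H\"older coefficients: the exponent $n/(2n+1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider uniformly elliptic Isaacs equations of order $\sigma\in(1,2]$ in
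$\R^n$ with $\gamma$-H\"older leading coefficients and bounded lower order
terms. The kernels may be nonsymmetric. We prove a comparison principle, and
hence uniqueness of viscosity solutions, for $\gamma>n/(2n+1)$ and arbitrary
ellipticity constants. For second order equations this lowers the exponent
$1/2$ of Ishii and Lions in every dimension. For $2-\frac1{n+1}\le\sigma<2$ we
show that $n/(2n+1)$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

When two players control a diffusion or a jump process until it leaves a
bounded open set $\Omega\subset\R^n$, the value of the game solves an Isaacs
equation
\begin{equation}\label{eq}
\cI u(x):=\inf_a\sup_b\bigl\{\cL_{ab}u(x)+\bb_{ab}(x)\cdot\nabla u(x)
-c_{ab}(x)u(x)+f_{ab}(x)\bigr\}=0\quad\text{in }\Omega .
\end{equation}
For diffusions, $\cL_{ab}u=\tr(A_{ab}(x)D^2u)$ and the order is $\sigma=2$.
For jump processes of order $\sigma\in(1,2)$,
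\[
\cL_{ab}u(x)=\int_{\R^n}\mu(u,x,y)\frac{k_{ab}(x,y)}{|y|^{n+\sigma}}\,dy,
\qquad \mu(u,x,y)=u(x+y)-u(x)-\nabla u(x)\cdot y .
\]
No symmetry in $y$ is assumed. The equation determines the value only if its
Dirichlet problem has at most one viscosity solution. We ask how much
regularity in $x$ this requires.

\subsection{The differences between Bellman and Isaacs equations}\

$\bullet$ A convex uniformly elliptic equation with H\"older data has classical
solutions, and uniqueness follows at once. Solutions of a nonconvex equation
may be no better than $C^{1,\alpha}$, with $\alpha$ as small as we like when
the ellipticity ratio is large \cite{NV}.

$\bullet$ Two such solutions have to be compared at different points. The
variation of the coefficients between these points is then multiplied by second
derivatives which may be unbounded.

\subsection{History and new results}
For $\sigma=2$, Ishii and Lions \cite{IL} proved comparison when the
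coefficients are H\"older continuous with exponent $\gamma>1/2$. Interior
$C^{1,\alpha}$ estimates allow exponents slightly below $1/2$; see Krylov
\cite{Kr}. That gain disappears as $\alpha\to0$. For measurable coefficients
uniqueness fails \cite{N}.

For $\sigma<2$, comparison is known for translation invariant operators
\cite{CS,KL} and for operators in L\'evy--It\^o form \cite{BI}. For kernels
depending on $x$ it is recorded as an open problem in \cite{SS,GMS,CLLT}. The
closest results are those of Mou and \'Swi\k{e}ch \cite{MS}, who use regularity
of one of the functions compared, and of Guillen, Mou and \'Swi\k{e}ch
\cite{GMS}, who couple the L\'evy measures by optimal transport. In \cite{CLLT}
a superlinear Hamiltonian allows $1/2$-H\"older dependence in a transport
metric. We know of no result which reaches an exponent below $1/2$ uniformly in
the order and the ellipticity constants. We prove the following.

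$\bullet$ For every $\sigma\in(1,2]$ and all ellipticity constants, a
subsolution of \eqref{eq} which lies below a solution outside $\Omega$ lies
below it in $\Omega$, provided that $\gamma>n/(2n+1)$
(Theorem~\ref{thm-A}). For $\sigma=2$ equality is allowed. Thus $\gamma=3/7$
suffices for second order equations in $\R^3$.

$\bullet$ For $2-\frac1{n+1}\le\sigma<2$ this statement is false for every
$\gamma<n/(2n+1)$, even without lower order terms (Theorem~\ref{thm-B}).

We do not decide whether the exponent is optimal for $\sigma=2$, nor the
endpoint case for $\sigma<2$. The counterexample has nonsymmetric kernels, and
it consists of a subsolution and a solution.

\subsection{Key observations}
Put $\kappa=\gamma/(1-\gamma)$, so that $\gamma>n/(2n+1)$ means
$(n+1)\kappa>n$.

$\bullet$ Our proof resembles the Alexandroff--Bakelman--Pucci (A-B-P) argument of
Kim and Lee \cite{KL}, which extends that of Caffarelli and Silvestre
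\cite{CS} to nonsymmetric kernels. At a contact point, the equation bounds in
measure how far the function falls below its tangent plane. This bounds the set
of slopes belonging to a small cube. As in \cite{KL}, the gradient term, which a nonsymmetric
kernel does not cancel, acts as a drift because
$\int_{|y|>r}|y|^{1-n-\sigma}dy<\infty$ for $\sigma>1$. The resulting class of
equations is preserved by zooming in.

$\bullet$ We count slopes for a difference $u-v$, with one more
parameter. Since the $f_{ab}$ are bounded, $(1+\theta)v$ almost solves
\eqref{eq} for small $\theta$. We therefore maximize
$u-(1+\theta)v-p\cdot x$ for all small $(p,\theta)\in\R^{n+1}$. At a suitable
scale $r$, the parameters whose maximum point lies in a given ball of radius
$r$ have measure $O(r^{(n+1)\kappa})$. There are only $O(r^{-n})$ disjoint such
balls. Multiplying a solution by a constant near $1$ is an old device in
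comparison proofs; what is new here is to count the multiplier as a slope.

$\bullet$ The counterexample shows that this count is exact. It uses
nonsymmetry in the opposite direction: a kernel can favor a jump $y$ without
favoring $-y$.

\subsection{Outline of the paper}
Section~\ref{sec-2} contains the definitions and a Lipschitz estimate.
Section~\ref{sec-3} proves the A-B-P estimate and the comparison principle.
Section~\ref{sec-4} gives the counterexample.

\section{Viscosity solutions}\label{sec-2}

\subsection{Definitions}
Fix $1<\sigma\le2$, $0<\gamma<1$ and $0<\lambda\le\Lambda$.

\begin{assumption}\label{ass}
For all $a,b$ and $x,x'\in\Omega$ the following hold.

$(a)$ If $\sigma<2$, then $k_{ab}$ is measurable in $y$,
$\lambda\le k_{ab}\le\Lambda$, and
$|k_{ab}(x,y)-k_{ab}(x',y)|\le\Lambda|x-x'|^\gamma$.

$(b)$ If $\sigma=2$, then $A_{ab}$ is symmetric,
$\lambda I\le A_{ab}\le\Lambda I$, and
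$|A_{ab}(x)-A_{ab}(x')|\le\Lambda|x-x'|^\gamma$.

$(c)$ The functions $\bb_{ab},c_{ab},f_{ab}$ are uniformly bounded and have a
common modulus of continuity, and $c_{ab}\ge0$.
\end{assumption}

In \cite{KL} the term $\nabla u(x)\cdot y$ is cut off outside $B_t$,
$t\ge1/2$. As $\sigma>1$, this only changes $\bb_{ab}$, and $(c)$ is preserved.

We use the notion of solution in \cite{CS,KL}. An upper semicontinuous function
$u$ is a \emph{subsolution} if, whenever $\varphi\in C^2$ touches $u$ from
above at $x\in\Omega$ in a ball around $x$, the function equal to $\varphi$ in
that ball and to $u$ elsewhere satisfies $\cI\ge0$ at $x$. Supersolutions are
defined symmetrically, and a \emph{solution} is both. We allow growth
$O(|x|^{1+s})$ with $s<\sigma-1$. For $\sigma=2$ only the values on
$\overline\Omega$ matter.

\subsection{Maximal operators}
Let $\sigma<2$ and put
\[
\|F\|=\int_{\R^n}\frac{|F(y)|}{|y|^{n+\sigma}}\,dy .
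\]
The maximal operator of our class is
$F\mapsto\Lambda\|F^+\|-\lambda\|F^-\|$. Hence, for $X,Y$ of finite norm,
\begin{equation}\label{diff}
\int\frac{X\,k_{ab}(x,\cdot)-Y\,k_{ab}(x',\cdot)}{|y|^{n+\sigma}}\,dy
\le2\Lambda\|(X-Y)^+\|-\lambda\|X-Y\|+\Lambda|x-x'|^\gamma\|Y\| .
\end{equation}
The next fact is as in \cite{CS,KL}.

\begin{lemma}\label{lem-eval}
Let a $C^2$ function $\varphi$ touch a subsolution $u$ from above at $x$, and
let $X(y)=u(x+y)-u(x)-\nabla\varphi(x)\cdot y$. Then $\|X\|<\infty$, and
$\cI u(x)\ge0$ holds with $X$ and $\nabla\varphi(x)$ in place of
$\mu(u,x,\cdot)$ and $\nabla u(x)$. The same is true for supersolutions, with
the inequalities reversed.
\end{lemma}

\begin{proof}
Let $X_\rho=\mu(\varphi,x,\cdot)$ in $B_\rho$ and $X_\rho=X$ elsewhere. The
norms $\|X_\rho^+\|$ and $\|X^+\|$ are bounded, and the equation gives
$\lambda\|X_\rho^-\|\le\Lambda\|X_\rho^+\|+C$. By Fatou's lemma
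$\|X\|<\infty$. Then $\|X_\rho-X\|\to0$ as $\rho\to0$, and we pass to the
limit.
\end{proof}

To subtract two equations we always use that a difference of two inf-sups is at
most the supremum of the differences.

\subsection{A Lipschitz estimate}

\begin{lemma}\label{lem-lip}
Let $0<s<\sigma-1$. Suppose that $V$ solves an equation of the form \eqref{eq}
in $B_4$ and that $|V(x)|\le(1+|x|)^{1+s}$. Then $\Lip(V;B_1)\le C$, where $C$
depends only on $n,\sigma,s,\gamma,\lambda,\Lambda$ and the bounds for the
lower order coefficients.
\end{lemma}

\begin{proof}
For $\sigma=2$ this is contained in the interior $C^{1,\alpha}$ estimate
\cite[Chapter 8]{CC}, \cite{Sw}. For $\sigma<2$ we use the method of \cite{IL};
compare \cite{BCI}. Fix $\epsilon\in(0,\frac12)$ with
$(n+1)\epsilon/2<\min\{\gamma,\sigma-1\}$, and let
$\varphi(z)=L(|z|-|z|^{1+\epsilon}/8)$. For $x_0\in B_1$ it suffices to show
that, for $L$ large,
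\[
V(x)-V(x')-\varphi(x-x')-128|x-x_0|^2\le0\quad\text{on }
\overline B_3\times\overline B_3 .
\]
Otherwise there is a positive maximum at $(\bar x,\bar x')$. Put
$z=\bar x-\bar x'$ and $t=|z|$. Then $|\bar x-x_0|\le1/2$ and $0<t\le64/L$. Let
$X,Y$ be the increments of $V$ at $\bar x,\bar x'$ given by
Lemma~\ref{lem-eval}. Maximality gives
\begin{equation}\label{lipmax}
X(y)-Y(y')\le\mu(\varphi,z,y-y')+128|y|^2\qquad(|y|,|y'|\le1).
\end{equation}
Taking $y'=y$, and using the growth of $V$ for $|y|>1$, we get
$\|(X-Y)^+\|\le C$. Taking $y'=0$, and then $y=0$, we bound $X^+$ and $Y^-$ in
$B_1$ by $CL\min\{|y|^2/t,|y|\}$. Therefore
$\|Y\|\le CLt^{1-\sigma}+\|X-Y\|$. The same two choices give
\[
X(y)-Y(y)\le\varphi(z+y)+\varphi(z-y)-2\varphi(z)+128|y|^2 .
\]
Suppose that $|y|\le t/2$ and that the angle between $y$ and $z$ is at most
$c_0t^{\epsilon/2}$, with $c_0$ small. On the segment $[z-y,z+y]$ the radial
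eigenvalue of $D^2\varphi$ is at most $-cLt^{\epsilon-1}$ and the others are at
most $2L/t$. So the right side is at most $-cLt^{\epsilon-1}|y|^2$ for $L$
large. Integration over this cone gives
$\|X-Y\|\ge cLt^{1-\sigma+(n+1)\epsilon/2}$.

By \eqref{diff}, the equations give
$\lambda\|X-Y\|\le\Lambda t^\gamma\|Y\|+CL$. Hence
$t^{1-\sigma+(n+1)\epsilon/2}\le C(t^{1-\sigma+\gamma}+1)$, which is false for
small $t$.
\end{proof}

\section{An Alexandroff--Bakelman--Pucci estimate with $n+1$ slopes}
\label{sec-3}

\subsection{Contact points}

\begin{thm}\label{thm-A}
Let $1<\sigma\le2$ and let Assumption~\ref{ass} hold. Let $u$ be a bounded
subsolution and $v$ a bounded, uniformly continuous solution of \eqref{eq},
with $u\le v$ in $\R^n\setminus\Omega$. If $\gamma>n/(2n+1)$, then $u\le v$ in
$\Omega$.

If $v\in C^{1,\alpha}_{\rm loc}(\Omega)$ with $0<\alpha<\sigma-1$, it suffices
that $\frac{\gamma}{1-\gamma}>\frac n{n+1}(1-\alpha)$.
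\end{thm}

Solutions of second order equations are locally $C^{1,\alpha}$ for some
$\alpha>0$ \cite{CC,Sw}, so the theorem has the following consequence.

\begin{cor}
The Dirichlet problem for \eqref{eq} has at most one bounded, uniformly
continuous solution if $\gamma>n/(2n+1)$. If $\sigma=2$, this also holds for
$\gamma=n/(2n+1)$.
\end{cor}

In the rest of this section we suppose that $M=\sup(u-v)>0$. We put $\alpha=0$
for the first assertion of the theorem. Constants may depend on the equation
and on $u,v$. Fix $s$ with
\[
0<s<\sigma-1,\qquad s\ge\alpha,\qquad s+\kappa>\sigma-1 .
\]
Choose $\pi\in C_c^\infty(\R^n;\R^n)$ with $\pi(x)=x$ near $\overline\Omega$.
If $\sigma<2$, let $\psi=0$. If $\sigma=2$, choose $\psi\in C_c^\infty(\R^n)$
with $\cL_{ab}\psi+\bb_{ab}\cdot\nabla\psi\ge1$ in $\Omega$; an exponential,
cut off outside $\Omega$, will do. For $\xi=(p,\theta)\in\R^{n+1}$ set
\[
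\phi_\xi=p\cdot\pi-\vep_0\psi,\qquad w_\xi=u-(1+\theta)v-\phi_\xi .
\]
We fix $\vep_0>0$ and take $|\xi|<\delta_0<1/2$, both so small that
$|\theta v|+|\phi_\xi|\le M/8$. Then $\max w_\xi\ge7M/8$, while
$w_\xi\le M/8$ outside $\Omega$. A maximum point of $w_\xi$ is called a
\emph{contact point} for $\xi$. All contact points lie in the compact set
$\cS=\{u-v\ge3M/4\}\subset\Omega$. Fix $\rho_0\le1$ with
$10\rho_0\le\operatorname{dist}(\cS,\partial\Omega)$.

For $x\in\cS$ let $\ell_{x,r}$ be a best affine approximation of $v$ in
$L^\infty(B_r(x))$, and let $h(x,r)$ be the error. Define
\[
g(x,r)=r^s\sup_{R\ge r}\,\max\bigl\{1,\,h(x,R)R^{-1-s}\bigr\}.
\]
By Lemma~\ref{lem-lip}, $v$ is locally Lipschitz. So for $r\le\rho_0$ the slope
of $\ell_{x,r}$ is bounded. Also $h(x,R)\le CR^{1+\alpha}$ for all $R$, and
hence
\begin{equation}\label{gbound}
g(x,r)\le Cr^\alpha\qquad(r\le\rho_0).
\end{equation}
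Comparing the functions $\ell_{x,R}$ at dyadic radii, we see that the slopes of
$\ell_{x,R}$ and $\ell_{x,r}$ differ by at most $Cg(x,r)(R/r)^s$, and that
\begin{equation}\label{growth}
|v-\ell_{x,r}|\le Cg(x,r)\,R\,(R/r)^s\quad\text{in }B_R(x),\qquad R\ge r .
\end{equation}
For $R\le\rho_0$, the function $(v-\ell_{x,R})(x+R\,\cdot)/(Rg(x,R))$ solves an
equation of the same class. Its drift is $O(R^{\sigma-1})$, and its free term,
which includes the zeroth order term, is $O(R^{\sigma-1}/g(x,R))=O(1)$.
Lemma~\ref{lem-lip} therefore gives
\begin{equation}\label{lipg}
\Lip(v-\ell_{x,r};B_R(x))\le Cg(x,r)(R/r)^s,\qquad r\le R\le\rho_0 .
\end{equation}

\subsection{Key lemma for the A-B-P estimate}

\begin{lemma}\label{lem-key}
There are $\delta_0,r_0,\epsilon_*,C>0$ with the following property. Let
$|\xi|<\delta_0$, let $\hat x$ be a contact point for $\xi$, let $r<r_0$, and
put $E=g(\hat x,r)r^{1+\kappa}$. Then

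$(a)$ $r^\sigma\le CE$;

$(b)$ $\bigl|\{x\in B_r(\hat x):w_\xi(x)<w_\xi(\hat x)-tE\}\bigr|
\le Ct^{-\epsilon_*}r^n$ for all $t>0$.
\end{lemma}

\begin{proof}
Write $g=g(\hat x,r)$, $d=r^{1+\kappa}$ and $\eta=d/g$. Then
\[
E=gd=\eta g^2,\qquad d^\gamma=d/r .
\]
By $o(1)$ we mean a quantity tending to $0$ with $r$, uniformly in $\xi$ and
$\hat x$. The function $\tilde v=(1+\theta)v$ solves \eqref{eq} with
$(1+\theta)f_{ab}$ in place of $f_{ab}$. Let $q$ be the slope of
$(1+\theta)\ell_{\hat x,r}$, and set
\[
U=u-\phi_\xi-w_\xi(\hat x)-q\cdot x,\qquad V=\tilde v-q\cdot x .
\]
Then $U-V=w_\xi-w_\xi(\hat x)\le0$, with equality at $\hat x$, and
$\Lip(V;B_{3r}(\hat x))\le Cg$. For small $r$,
\begin{equation}\label{pos}
u(x)-\tilde v(x')\ge U(x)-V(x')+M/2\qquad\text{if }|x-x'|\le Cd .
\end{equation}

\emph{The case $\sigma<2$.} Let $\zeta(x)=C_1E|x-\hat x|^2/r^2$, and let
$(\bar x,\bar x')$ maximize
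\[
U(x)-V(x')-\frac{|x-x'|^2}{2\eta}-\zeta(x)
\]
over $\overline B_{2r}(\hat x)^2$. The maximum is nonnegative, and
$U(x)-V(x')\le Cg|x-x'|$. So if $C_1$ is large,
\[
|\bar x-\bar x'|\le Cd,\qquad|\bar x-\hat x|\le r/4,\qquad
0\le U(\bar x)-V(\bar x')\le CE .
\]
Put $P=(\bar x-\bar x')/\eta$, so that $|P|\le Cg$, and
\begin{align*}
X(y)&=U(\bar x+y)-U(\bar x)-(P+\nabla\zeta(\bar x))\cdot y,\\
Y(y)&=V(\bar x'+y)-V(\bar x')-P\cdot y .
\end{align*}
Maximality gives
\begin{equation}\label{max}
X(y)\le Y(y')+\frac{|y-y'|^2}{2\eta}+C_1E\frac{|y|^2}{r^2}
\qquad(|y|,|y'|\le r).
\end{equation}
We apply Lemma~\ref{lem-eval} to $u$ at $\bar x$ and to $\tilde v$ at
$\bar x'$. The increments are $X+\mu(\phi_\xi,\bar x,\cdot)$ and $Y$, and
$\|\mu(\phi_\xi,\bar x,\cdot)\|\le C|p|$. The two gradients are bounded and
differ by $p+\nabla\zeta(\bar x)=p+o(1)$. By \eqref{pos} the zeroth order terms
have the favorable sign, up to $o(1)$. Thus \eqref{diff} gives
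\begin{equation}\label{sub}
\lambda\|X-Y\|\le2\Lambda\|(X-Y)^+\|+C\frac dr\|Y\|+C|\xi|+o(1).
\end{equation}

To estimate the first term on the right, write
\begin{equation}\label{XY}
X(y)-Y(y)=(U-V)(\bar x+y)+e(y),
\end{equation}
where
\[
e(y)=V(\bar x+y)-V(\bar x'+y)-\bigl(U(\bar x)-V(\bar x')\bigr)
-\nabla\zeta(\bar x)\cdot y .
\]
By \eqref{lipg}, $|e(y)|\le CE(1+|y|/r)$ for $|y|\le\rho_0/2$. For larger $y$
the same bound holds with an additional $o(1)$, by the uniform continuity of
$v$. The linear term is not cancelled by the kernel, but it is integrable since
$\sigma>1$. We obtain
\begin{equation}\label{eint}
\int_{|y|>r}\frac{|e(y)|}{|y|^{n+\sigma}}\,dy\le CEr^{-\sigma}+o(1).
\end{equation}
Together with $U\le V$ and \eqref{max} for $y'=y$, this gives
$\|(X-Y)^+\|\le CEr^{-\sigma}+o(1)$.

For the second term we couple the jumps, in the spirit of \cite{GMS}, by a
dilation. Let $\|\cdot\|_r$ be the part of the norm over $B_r$. Let $K$ be a
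large constant and $\tau=1-Kd/r$. By \eqref{max}, both $X(y)-Y(\tau y)$ and
$X(\tau y)-Y(y)$ are at most $C_KE|y|^2/r^2$ in $B_r$. A change of variables
gives
\[
\|X^+\|_r\le\tau^\sigma\|Y^+\|_r+C_KEr^{-\sigma},\qquad
\|Y^-\|_r\le\tau^\sigma\|X^-\|_r+C_KEr^{-\sigma}.
\]
Replacing $X$ by $Y$ costs at most $\|X-Y\|$ in each inequality, and
$1-\tau^\sigma\ge Kd/r$. By \eqref{growth}, the part of $\|Y\|$ outside $B_r$
is at most $Cgr^{1-\sigma}$. Hence
\[
\frac dr\|Y\|\le\frac2K\|X-Y\|+C_KEr^{-\sigma}.
\]
For $K$ large, \eqref{sub} becomes
\begin{equation}\label{final}
\|X-Y\|\le CEr^{-\sigma}+C|\xi|+o(1).
\end{equation}
Since $V-U\ge0$ everywhere and $V-U\ge M/2$ outside $\Omega$, \eqref{XY} and
\eqref{eint} give $\|X-Y\|\ge cM-CEr^{-\sigma}-o(1)$. For small $\delta_0$ and
$r_0$ this proves $(a)$. Now \eqref{final} reads $\|X-Y\|\le CEr^{-\sigma}$,
and \eqref{XY} yields $\int_{B_{2r}(\bar x)}(V-U)\le CEr^n$. Chebyshev's
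inequality gives $(b)$.

\emph{The case $\sigma=2$.} For $x\in B_{2r}(\hat x)$ put
\[
Z(x)=\max_{x'\in\overline B_{3r}(\hat x)}
\Bigl\{U(x)-V(x')-\frac{|x-x'|^2}{2\eta}\Bigr\}.
\]
Then $Z$ is upper semicontinuous, $U-V\le Z\le U-V+C_2E$, and every maximizer
satisfies $|x-x'|\le Cd$. Let $\varphi\in C^2$ touch $Z$ from above at $\bar x$,
and let $\bar x'$ be a maximizer. We apply the theorem on sums
\cite[Theorem 3.2]{CIL} to $U-\varphi$ and $V$. It gives closed jets $(P,X)$ and
$(P,Y)$, with $P=(\bar x-\bar x')/\eta$ bounded, such that
\[
\tr(A_{ab}(\bar x)X)-\tr(A_{ab}(\bar x')Y)
\le\frac C\eta\bigl|A_{ab}^{1/2}(\bar x)-A_{ab}^{1/2}(\bar x')\bigr|^2
\le\frac{Cd^{2\gamma}}\eta=\frac{CE}{r^2}.
\]
Also $\cL_{ab}\phi_\xi+\bb_{ab}\cdot\nabla\phi_\xi\le C|p|-\vep_0$. Let
$\mathcal P^\pm$ be the Pucci operators. Subtracting the equations and using
\eqref{pos}, we get for small $\delta_0$ and $r_0$
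\begin{equation}\label{Z}
\mathcal P^+(D^2\varphi(\bar x))+C|\nabla\varphi(\bar x)|
\ge\frac{\vep_0}2-\frac{CE}{r^2}-CZ(\bar x)^- .
\end{equation}
Maximize $Z-c_1|x-\hat x|^2$ over $\overline B_r(\hat x)$, where $c_1>0$ is
small compared with $\vep_0$. The maximum is nonnegative. If it is attained
inside, \eqref{Z} gives $\vep_0/4\le CE/r^2$. If it is attained on the
boundary, then $c_1r^2\le C_2E$. This proves $(a)$.

Since $Z$ is bounded uniformly in $r$, it follows from \eqref{Z} and $(a)$ that
$z=C_2E-Z\ge0$ satisfies
$\mathcal P^-(D^2z)-C|\nabla z|\le F$ in $B_{2r}(\hat x)$, where $F=CE/r^2$.
The Krylov--Safonov estimate for such lower semicontinuous supersolutions
\cite[Chapter 4]{CC}, \cite{IS} states that
\[
|\{z>t\}\cap B_r(\hat x)|\le Cr^n\bigl(z(\hat x)+r^2F\bigr)^{\epsilon_*}
t^{-\epsilon_*}.
\]
As $z(\hat x)\le C_2E$ and $V-U\le z$, this is $(b)$.
\end{proof}

\subsection{The A-B-P estimate and the comparison principle}
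Call a radius $r$ \emph{regular} at $x_0\in\cS$ if
$h(x_0,r)\ge\frac12rg(x_0,r)$. Let $\Xi(x_0,r)$ be the set of
$\xi\in B_{\delta_0}\subset\R^{n+1}$ having a contact point in $B_{5r}(x_0)$.

\begin{thm}\label{thm-abp}
Every contact point has arbitrarily small regular radii. If $r<r_0/6$ is
regular at $x_0$, then $\Xi(x_0,r)$ has outer measure at most
$Cg(x_0,r)^n\,r^{(n+1)\kappa}$.
\end{thm}

\begin{proof}
At a contact point, Lemma~\ref{lem-key}$(a)$ gives
$g(x_0,r)r^{-s}\ge cr^{\sigma-1-\kappa-s}\to\infty$. So $h(x_0,R)R^{-1-s}$ is
unbounded as $R\to0$, while it is bounded for $R$ away from $0$. For small
$\rho$, any radius at which it exceeds half of its supremum over
$[\rho,\infty)$ is regular. These radii tend to $0$ with $\rho$.

Now let $r$ be regular at $x_0$. Put $g=g(x_0,r)$ and $E=gr^{1+\kappa}$, and
let $q$ be the slope of $\ell=\ell_{x_0,r}$. If $\hat x\in B_{5r}(x_0)$, then
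$B_r(x_0)\subset B_{6r}(\hat x)$ and $g(\hat x,6r)\le Cg$. Take
$\xi,\xi'\in\Xi(x_0,r)$ and apply Lemma~\ref{lem-key}$(b)$ to both, with radius
$6r$. For a suitable constant $c$, the function
\[
F=w_{\xi'}-w_\xi-c=(\theta-\theta')v+(p-p')\cdot x-c
\]
satisfies $|F|\le CtE$ in $B_r(x_0)$ outside a set of measure
$Ct^{-\epsilon_*}r^n$. Write $F=(\theta-\theta')(v-\ell)+\ell'$, where $\ell'$
is affine with slope $\bar p=p-p'+(\theta-\theta')q$. Put
$D=|\theta-\theta'|g+|\bar p|$. By \eqref{lipg}, $\Lip(F;B_r(x_0))\le CD$, and
so
\[
\sup_{B_r(x_0)}|F|\le CtE+Ct^{-\epsilon_*/n}Dr .
\]
On the other hand,
$\sup|F|\ge|\theta-\theta'|h(x_0,r)\ge\frac12|\theta-\theta'|gr$ and
$|\bar p|r\le\sup|\ell'|\le\sup|F|+|\theta-\theta'|gr$. Thus
$Dr\le C\sup|F|$. Fixing $t$ large, we get $Dr\le CE$, that is,
\[
|\theta-\theta'|\le Cr^\kappa,\qquad|p-p'+(\theta-\theta')q|\le Cgr^\kappa .
\]
For fixed $\xi'$ these inequalities define a sheared cylinder of the stated
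measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-A}]
Fix a small $\rho>0$. By Vitali's lemma there are disjoint balls
$B_{r_i}(x_i)$, with $r_i<\rho$ regular at $x_i$, such that the balls
$B_{5r_i}(x_i)$ cover all contact points. Every $\xi\in B_{\delta_0}$ has a
contact point. By Theorem~\ref{thm-abp} and \eqref{gbound},
\[
|B_{\delta_0}|\le C\sum_ir_i^{n\alpha+(n+1)\kappa}
\le C\rho^{(n+1)\kappa-n(1-\alpha)}\sum_ir_i^n .
\]
The last sum is bounded and the exponent of $\rho$ is positive. Letting
$\rho\to0$ gives a contradiction. Hence $M\le0$.
\end{proof}

\begin{remark}
The proof also works for sup-inf operators. Changing signs, we can therefore
compare a solution with a supersolution.
\end{remark}

\begin{remark}
If $\kappa>\sigma-1$, then Lemma~\ref{lem-key}$(a)$ alone contradicts
\eqref{gbound}. The count in Theorem~\ref{thm-abp} is needed when
$\sigma>2-\frac1{n+1}$, which includes all second order equations.
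\end{remark}

\section{Optimality of the exponent}\label{sec-4}

\subsection{Special functions}

\begin{thm}\label{thm-B}
Let $n\ge1$, $2-\frac1{n+1}\le\sigma<2$ and $0<\gamma<n/(2n+1)$. There are a
ball $\Omega$ centered at $0$, an operator $\cI=\inf_a\sup_b\cL_{ab}$
satisfying Assumption~\ref{ass} for some $\lambda,\Lambda$, and bounded
functions $u,v\in C^{1,\alpha}(\R^n)$, $\alpha>0$, such that in the viscosity
sense
\[
\cI u\ge0=\cI v\ \text{ in }\Omega,\qquad
u\le v\ \text{ in }\R^n\setminus\Omega,\qquad u(0)>v(0).
\]
\end{thm}

We use only that $\kappa<\min\{\sigma-1,\frac n{n+1}\}$. Fix
$\alpha\in(0,\kappa]$ and $\beta'$ such that
\[
\beta:=\alpha+\kappa<\sigma-1,\qquad\beta<\beta'<\tfrac n{n+1},
\]
and put $\nu=\sigma-1-\alpha$. Let $N$ be large, $r_k=N^{-k}$ and
$\delta=N^{-\beta'}$. The constants in $O(\cdot)$, and those called absolute,
do not depend on $N$. Other constants may depend on $N$.

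\emph{A tree in $\R^{n+1}$.} Since $\beta'<n/(n+1)$, we have
$(\delta N)^n\gg\delta^{-1}$. So there are $1000/N$-separated points
$o_j\in B_{\delta/8}\subset\R^n$, $|j|\le1/\delta$, with $o_0=0$. Let
\[
\cN=\{(\delta i+o_j,\delta j):(i,j)\in\mathbb Z^n\times\mathbb Z,\
|\delta(i,j)|\le0.85\}\subset B_{0.9}.
\]
This set contains $0$, is $3\delta/4$-separated, and is $C_0\delta$-dense in
$B_{0.8}$ with $C_0$ absolute. The projections of its points to $\R^n$ are
$1000/N$-separated.

For a point $Q=(x_Q,t_Q)$ labelled with a generation $k$, put
\[
\Theta_Q(x,t)=\bigl((x-x_Q)/r_k,\ (t-t_Q)/r_k^{1+\alpha}\bigr).
\]
The origin is the \emph{node} of generation $0$. The \emph{pegs} of a node $Q$
of generation $k$ are the points of $\Theta_Q^{-1}(\cN)$, and they have
generation $k+1$. Those with $|\Theta_Q|\le1/2$ are again nodes, the children
of $Q$. The points $x_Q$ of generation $k$ are $1000r_k$-separated. Let
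$\Sigma$ be the closure of the set of all $x_Q$ with $Q$ a node.

For $z\in B_1\setminus\Sigma$, let $k(z)$ be the largest generation $k$ of a
node $Q$ with $|z-x_Q|<100r_k$, and put $\rho(z)=r_{k(z)}$. We take
$\Omega=B_{r_{k_0}}$ with $k_0$ large, so that $k(z)\ge k_0$ in $\Omega$.

\emph{The function $v$.} Fix a nonzero odd function $\Phi\in C_c^\infty(B_1)$
and a vector $\mathbf e$ of length $10$. Choose $\psi\in C_c^\infty(B_1)$ with
$\psi=\hat t$ on $B_{200/N}(\hat x)$ for every $(\hat x,\hat t)\in\cN$, and
$\vep_1>0$ with $\|\vep_1\psi\|_{C^3}\le1/N$. With sums over the nodes of
generation $k$, set
\[
\Phi_k=r_k^{1+\alpha}\sum_Q\Phi\Bigl(\frac{x-x_Q}{r_k}-\mathbf e\Bigr),\qquad
v_k=\Phi_k+\vep_1r_k^{1+\alpha}\sum_Q\psi\Bigl(\frac{x-x_Q}{r_k}\Bigr),
\]
and let $v=\sum_{k\ge0}v_k$. The supports of the $\Phi_k$ are disjoint, and
$|D^mv_k|=O(r_k^{1+\alpha-m})$ for $m\le3$. Hence $v\in C^{1,\alpha}$ has
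compact support, and $\nabla v=0$ on $\Sigma$. For a node $Q$ of generation
$k$,
\begin{equation}\label{self}
v(x)=\vep_1t_Q+r_k^{1+\alpha}v\bigl((x-x_Q)/r_k\bigr)
\qquad\text{for }|x-x_Q|<200r_k .
\end{equation}
Every peg lies on the graph $Z(x)=(x,v(x)/\vep_1)$.

Write $J_z=\mu(v,z,\cdot)$, so that $|J_z(y)|\le C|y|^{1+\alpha}$. Let
$z\in\Omega\setminus\Sigma$, $k=k(z)$ and $\rho=\rho(z)$. All $v_j$ with $j>k$
vanish in $B_{50r_{k+1}}(z)$, so $|D^mv|\le C\rho^{1+\alpha-m}$ there for
$m=2,3$. Splitting the integrals at $|y|=r_{k+1}$ gives
\begin{equation}\label{Jb}
\|J_z\|\le C\rho^{-\nu},\qquad
\|J_z-J_{z+h}\|\le C|h|\rho^{-\nu-1}\quad\text{if }|h|\le r_{k+1}.
\end{equation}

\emph{The function $w$.} Let $R=\delta N/8$. Choose a smooth
$\chi:[0,\infty)\to[0,1]$, with $\chi'=O(1)$, which equals $t$ near $0$, equals
$1$ on $[\frac1{10},R]$, and vanishes on $[2R,\infty)$. On $\R^{n+1}$ put
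$\Psi(Z)=\int_{|Z|}^\infty\chi$. This is a cone with a rounded tip, and
\begin{equation}\label{cone}
\begin{gathered}
D^2\Psi=O(1),\qquad0\le\Psi\le2R,\\
\Psi(0)-\Psi(Z)\ge\tfrac12\min\{|Z|,R\}\quad\text{for }|Z|\ge\tfrac14 .
\end{gathered}
\end{equation}
Let $W_0=\Psi$. For $k\ge1$ let $W_k=r_k^{1+\beta}\sum_P\Psi\circ\Theta_P$,
summed over the pegs of generation $k$. The terms of this sum have disjoint
supports. Define
\[
W=\sum_{k\ge0}W_k,\qquad w(x)=W(Z(x)).
\]
Each $W_k$ is maximal at $0$, and $W_0$ strictly so. Hence
$w(0)>\sup_{\R^n\setminus\Omega}w$.

We have $\nabla w=\mathbf a+\vartheta\nabla v$, where $\mathbf a$ and
$\vartheta$ are the sums of $\mathbf a_j=(\nabla_xW_j)\circ Z$ and
$\vartheta_j=\vep_1^{-1}(\partial_tW_j)\circ Z$. These terms are supported
within distance $Cr_j$ of $\Sigma$, where $|\nabla v|\le Cr_j^\alpha$.
Therefore
\[
|\mathbf a_j|+r_j|\nabla\mathbf a_j|\le Cr_j^\beta,\qquad
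|\vartheta_j|+r_j|\nabla\vartheta_j|\le Cr_j^\kappa .
\]
So $\mathbf a\in C^\beta$, $\vartheta\in C^\kappa$ and $w\in C^{1,\alpha}$. For
$z$ as above, the terms with $j\ge k+2$ vanish in $B_{50r_{k+1}}(z)$, and $w$
is smooth there. The function $H_z=\mu(w,z,\cdot)-\vartheta(z)J_z$ satisfies
\[
\nabla H_z(y)=\mathbf a(z+y)-\mathbf a(z)
+\bigl(\vartheta(z+y)-\vartheta(z)\bigr)\nabla v(z+y).
\]
Since $|\nabla v(z+y)|\le C(\rho+|y|)^\alpha$ and $\beta<\sigma-1$, we obtain
\begin{equation}\label{H}
|\nabla H_z(y)|\le C\min\{\rho^{\beta-1}|y|,|y|^\beta\},\qquad
\|H_z\|\le C\rho^{\kappa-\nu}.
\end{equation}

\subsection{Key lemmas}
Write $\Delta_yf(z)=f(z+y)+f(z-y)-2f(z)$. We estimate the generations after $j$
by their size, and those before $j$ by their second derivatives. This gives,
for every $z'$,
\begin{equation}\label{gen}
\Delta_yv(z')=\Delta_y\Phi_j(z')+O(N^{\alpha-1}r_j^{1+\alpha})
\qquad(|y|\le14r_j).
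\end{equation}
Suppose that $|z-x_Q|\le r_j$ for a node $Q$ of generation $j$. Such a node
exists for all $j<k(z)$ if $z\notin\Sigma$, and for all $j$ if $z\in\Sigma$.
For $\zeta\in B_3$ put $y_\zeta=x_Q-z+r_j(\mathbf e+\zeta)$. Then
$6r_j\le|y_\zeta|\le14r_j$, and $\Phi_j$ vanishes at $z$ and at $z-y_\zeta$.
Hence
\begin{equation}\label{mark}
\Delta_{y_\zeta}v(z)=r_j^{1+\alpha}\bigl(\Phi(\zeta)+O(N^{\alpha-1})\bigr).
\end{equation}
Now $\Delta_yv(z)=J_z(y)+J_z(-y)$, and $\Phi$ takes both signs. Taking
$j=k(z)-1$ and $N$ large, we get
\begin{equation}\label{Jl}
\|J_z^\pm\|\ge c\rho(z)^{-\nu}\qquad(z\in\Omega\setminus\Sigma).
\end{equation}

\begin{lemma}\label{lem-bal}
If $N$ is large, then for all $z,z'\in\Omega\setminus\Sigma$ and $m\ge0$ the
function $Y=J_z-mJ_{z'}$ satisfies $\|Y^\pm\|\ge c\|Y\|$.
\end{lemma}

\begin{proof}
Exchanging $z$ and $z'$ if necessary, we assume that $m\le1$. Let $k=k(z)$,
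$T=\min\{\|Y^+\|,\|Y^-\|\}$ and $\widetilde Y(y)=Y(y)+Y(-y)$.

For $\tau\in\R^n$ consider on $B_3$ the functions
\[
\Phi(\zeta)-m\Phi(\zeta+\tau)\qquad\text{and}\qquad
\Phi(\zeta)-m\Phi(\tau-\zeta).
\]
There is an absolute $c>0$ such that the positive and negative parts of the
first have integrals at least $c\min\{1,|\tau|+1-m\}$, and those of the second
have integrals at least $c$. For $|\tau|\ge2$ this holds because the supports
are disjoint. For $|\tau|\le2$ both functions are supported in $B_3$ and have
mean zero, so it suffices to bound their $L^1$ norms. By the Fourier transform
and the oddness of $\Phi$, the second never vanishes identically, and the first
does so only for $(m,\tau)=(1,0)$. The claim follows from compactness and the
linear independence of $\Phi,\partial_1\Phi,\dots,\partial_n\Phi$.

\emph{Step 1.} Let $j<k$, let $Q$ and $y_\zeta$ be as in \eqref{mark}, and
suppose that $z'\notin\operatorname{supp}\Phi_j$. The two balls
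$\{z'\pm y_\zeta:\zeta\in B_3\}$ are between $12r_j$ and $16r_j$ apart. So at
most one of them meets a bump of $\Phi_j$, and it meets only one. By
\eqref{gen}, $r_j^{-1-\alpha}\widetilde Y(y_\zeta)$ is one of the two functions
above, up to $O(N^{\alpha-1})$.

Hence, if $Tr_j^\nu\le c_1$ with $c_1$ small, it is the first one and
$|\tau|\le1$. This means that $z'-x_{Q'}=z+h-x_Q$ for a node $Q'$ of generation
$j$, where $h=r_j\tau$. By \eqref{self},
\begin{equation}\label{align}
Y=J_z-mJ_{z+h}\quad\text{in }B_{100r_j},\qquad|h|\le r_j .
\end{equation}

\emph{Step 2.} Suppose that \eqref{align} holds, that $j\le i<k$, and that
$|h|\le r_i$. Let $Q$ and $y_\zeta$ now refer to generation $i$. In
$B_{200r_i}(x_Q)$, the function $v-\Phi_i$ is a constant plus a function of
size $O(N^{-1}r_i^{1+\alpha})$ with gradient $O(N^{-\alpha}r_i^\alpha)$.
Therefore
\[
r_i^{-1-\alpha}\widetilde Y(y_\zeta)=\Phi(\zeta)-m\Phi(\zeta+h/r_i)
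+O\bigl(N^{-\alpha}(|h|/r_i+1-m)\bigr).
\]
For large $N$ it follows that
\begin{equation}\label{fine}
|h|/r_i+1-m\le C_1Tr_i^\nu .
\end{equation}

\emph{Step 3.} Let $c_2=\min\{c_1,N^{-2}/C_1\}$. Suppose first that
$Tr_{k-2}^\nu\le c_2$, and let $j_0\ge0$ be the least index with
$Tr_{j_0}^\nu\le c_2$. Choose $j\in\{j_0,j_0+1\}$ with
$z'\notin\operatorname{supp}\Phi_j$; if $j_0=0$ we can and do take $j=0$.
Step 1 gives \eqref{align}. We apply Step 2 for $i=j,\dots,k-1$ in turn. Each
application gives $|h|\le r_{i+2}$, which allows the next. The last one,
together with \eqref{Jb}, gives $\|J_z-mJ_{z+h}\|\le CT$.

If $j=0$, then $z'=z+h$ and we are done. Otherwise the part of $\|Y\|$ outside
$B_{100r_j}$ is at most $Cr_j^{-\nu}$. This is at most $CT$ by the minimality
of $j_0$.

Suppose now that $Tr_{k-2}^\nu>c_2$. Then $\|J_z\|\le CT$. Since
$mJ_{z'}^\mp\le Y^\pm+|J_z|$, \eqref{Jb} and \eqref{Jl} give
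$m\|J_{z'}\|\le CT$. Again $\|Y\|\le CT$.
\end{proof}

\begin{lemma}\label{lem-hull}
Let $N$ and then $k_0$ be large, and let $z\in\Omega\setminus\Sigma$ and
$\rho=\rho(z)$. There are points $y_i\in B_{C\rho}$ and weights $p_i\ge0$, with
$\sum p_i=1$, such that
\[
\sum p_iy_i=0,\quad\sum p_iv(z+y_i)=v(z),\quad
\sum p_iw(z+y_i)\ge w(z)+c\rho^{1+\beta}.
\]
Consequently $F=\mu(w,z,\cdot)+mJ_z$ satisfies $\|F^+\|\ge c\|F\|$ for every
$m\in\R$.
\end{lemma}

\begin{proof}
Let $Z=Z(z)$. We first find a node $Q$, of generation $l$ with $r_l$ comparable
to $\rho$, such that
\begin{equation}\label{goodnode}
|\Theta_Q(Z)|\le0.6,\qquad|\Theta_P(Z)|\ge\tfrac14\ \text{ for every peg $P$ of $Q$}.
\end{equation}
By \eqref{self}, $|\Theta(Z)|\le C$ for the node defining $k(z)$. Passing from
a node to its parent turns a bound $b$ into $\frac12+b/N$. So $|\Theta(Z)|\le0.6$
after a bounded number of steps. Let $Q_*$ be a node of largest generation with
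this property. That generation is between $k(z)-C$ and $k(z)$.

If $Q_*$ fails \eqref{goodnode}, then the offending peg is not a node, by
maximality. Hence $|\Theta_{Q_*}(Z)|\ge\frac12-\frac1N>\frac14$, and the parent
of $Q_*$ satisfies \eqref{goodnode}.

We now use the coordinates $\Theta_Q$ and divide $W$ by $r_l^{1+\beta}$. Let
$Z'\in\cN$ be nearest to $Z$, and let $e=|Z-Z'|\le C_0\delta$. By density, the
convex hull of $\cN\cap\overline B_{3C_0\delta}(Z')$ contains
$\overline B_{C_0\delta}(Z')$. So $Z=\sum p_iZ_i$ with $Z_i$ in this part of
$\cN$, and with total weight at most $e/(C_0\delta)$ on the points other than
$Z'$. Thus $\sum p_i|Z_i-Z|^2=O(\delta e)$. We split
$\sum p_iW(Z_i)-W(Z)$ by generations and use \eqref{cone}.

$\bullet$ The generations up to $l$ have total Hessian
$O(\sum_{i\ge0}N^{i(\beta-1)})=O(1)$. They contribute $O(\delta e)$.

$\bullet$ Generation $l+1$ equals $N^{-1-\beta}\Psi(0)$ at every $Z_i$. At $Z$
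it equals $N^{-1-\beta}\Psi(Z'')$, where $|Z''|\ge\max\{Ne,\frac14\}$. It
contributes at least $cN^{-\beta}\max\{e,1/N\}$, with $c$ absolute.

$\bullet$ The later generations contribute
$O(RN^{-2-2\beta})=O(\delta N^{-1-2\beta})$.

Since $\delta\ll N^{-\beta}$, the total is at least $cN^{-1-\beta}$. The pegs
lie on the graph, so they have the form $Z(z+y_i)$. This proves the first
assertion.

Write $F=H_z+m'J_z$. If $|m'|\ge C_2\rho^\kappa$ with $C_2$ large, the second
assertion follows from \eqref{Jb}, \eqref{Jl} and \eqref{H}. Otherwise
$\|F\|\le C\rho^{\kappa-\nu}$, and $|\nabla F|\le C\rho^\beta$ in
$B_{2C\rho}$. By the first assertion, $\sum p_iF(y_i)\ge c\rho^{1+\beta}$. So
$F\ge c'\rho^{1+\beta}$ on a ball of radius $c'\rho$ around some $y_i$. Hence
$\|F^+\|\ge c\rho^{1+\beta-\sigma}=c\rho^{\kappa-\nu}$.
\end{proof}

\subsection{The operator}
As in \cite{NV}, the equation is built from the functions that are to solve it.

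\begin{proof}[Proof of Theorem \ref{thm-B}]
Let $c<1$ be a constant valid in Lemmas~\ref{lem-bal} and \ref{lem-hull}. Put
$\Lambda_0=2/c$ and $\cM^+F=\Lambda_0\|F^+\|-\|F^-\|$. Then
\begin{equation}\label{Mpos}
\cM^+F\ge\|F\|\qquad\text{whenever }\|F^+\|\ge c\|F\| .
\end{equation}
For $z'\in\Omega\setminus\Sigma$, let $\mathcal K_{z'}$ be the set of
measurable $k:\R^n\to[1,\Lambda_0]$ with
$\int J_{z'}k\,|y|^{-n-\sigma}dy\le0$. It is nonempty by Lemma~\ref{lem-bal}.
Define
\[
\cI\varphi(x)=\inf_{z'\in\Omega\setminus\Sigma}\
\sup_{k\in\mathcal K_{z'},\ \|e\|_\infty\le1}\
\int\mu(\varphi,x,y)\,
\frac{k(y)+\frac12|x-z'|^\gamma e(y)}{|y|^{n+\sigma}}\,dy .
\]
This has the form \eqref{eq}: take $a=z'$, and let $b$ range over the maps
$z'\mapsto(k,e)$. Assumption~\ref{ass} holds with $\lambda=\frac12$ and
$\Lambda=\Lambda_0+1$. The set of functions with values in $[1,\Lambda_0]$ is
convex and weak-$*$ compact. So the minimax theorem gives, with
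$F=\mu(\varphi,x,\cdot)$,
\begin{equation}\label{minimax}
\cI\varphi(x)=\inf_{z'}\ \inf_{m\ge0}
\Bigl\{\cM^+(F-mJ_{z'})+\tfrac12|x-z'|^\gamma\|F\|\Bigr\}.
\end{equation}

Choose $c_0$ with $\sup_{\R^n\setminus\Omega}w<c_0<w(0)$, and let
$u=v+\vep(w-c_0)$ with $\vep>0$ small. Then $u\le v$ outside $\Omega$ and
$u(0)>v(0)$.

Let $z\in\Sigma$. By \eqref{mark}, for every $j$ the second differences of $v$
at $z$ with $|y|\le14r_j$ take values above $cr_j^{1+\alpha}$ and below
$-cr_j^{1+\alpha}$. The same is true of $u$, because $w\in C^{1,\alpha}$ and
$\vep$ is small. So no $C^2$ function touches $u$ or $v$ at $z$ from either
side, and there is nothing to check.

Let $z\in\Omega\setminus\Sigma$ and $\rho=\rho(z)$. Both functions are smooth
near $z$, so we may evaluate $\cI$ classically. Taking $z'=z$ and $m=1$ in
\eqref{minimax} gives $\cI v(z)\le0$. Lemma~\ref{lem-bal} and \eqref{Mpos} give
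$\cI v(z)\ge0$.

It remains to show that $\cI u(z)\ge0$. Put
\[
F=\mu(u,z,\cdot)=(1+\vep\vartheta(z))J_z+\vep H_z .
\]
For small $\vep$, $\|F\|$ is comparable to $\rho^{-\nu}$, with constants
independent of $\vep$. Fix $z'$ and $m\ge0$, and let $d=|z-z'|$. The last term
in \eqref{minimax} is at least $c_3d^\gamma\rho^{-\nu}$. We use the identities
$(1+\kappa)\gamma=\kappa$ and $(1+\kappa)(1-\gamma)=1$.

Suppose that $d\ge\vep\rho^{1+\kappa}$. By Lemma~\ref{lem-bal} and \eqref{H},
\[
\cM^+(F-mJ_{z'})\ge-\Lambda_0\vep\|H_z\|\ge-C\vep\rho^{\kappa-\nu}
\ge-C\vep^{1-\gamma}d^\gamma\rho^{-\nu}.
\]

Suppose that $d<\vep\rho^{1+\kappa}$. By \eqref{Jb},
$\|J_z-J_{z'}\|\le C\vep^{1-\gamma}d^\gamma\rho^{-\nu}$. In particular
$\|J_{z'}\|$ is comparable to $\rho^{-\nu}$. If $m$ exceeds a large constant
$m_0$, then by \eqref{Mpos}
\[
\cM^+(F-mJ_{z'})\ge m\|J_{z'}\|-\Lambda_0\|F\|\ge0 .
\]
If $m\le m_0$, we note that $F-mJ_z$ is $\vep$ times a function covered by
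Lemma~\ref{lem-hull}. So $\cM^+(F-mJ_z)\ge0$, and
\[
\cM^+(F-mJ_{z'})\ge-\Lambda_0m_0\|J_z-J_{z'}\|
\ge-C\vep^{1-\gamma}d^\gamma\rho^{-\nu}.
\]

In every case the expression in \eqref{minimax} is nonnegative once
$C\vep^{1-\gamma}\le c_3$. This completes the proof.
\end{proof}

\end{document}
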